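# Success Probability Limits of One-Round Collective Coin Flipping against Linear-Size Coalitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-round collective coin flipping, where $n$ players broadcast one bit each and a coalition of $\tau n$ players chooses its bits after seeing the others. The success probability of a protocol is the largest $\varepsilon$ such that each outcome occurs with probability at least $\varepsilon$, whatever the coalition does. Chor's conjecture of 1989 would imply that $\varepsilon$ is exponentially small for every $\tau>0$. The known counterexamples to the conjecture protect only one outcome, so they leave this consequence undecided. We show that it holds if and only if $\tau>1/3$, and we determine the optimal exponent for every $\tau<1/2$. For $\tau<1/3$, we prove that the optimal success probability lies between two stretched exponentials, and equals $\exp(-n^{\Theta(\tau)})$ for small $\tau$. The achievability part combines random committees, threshold decoding and a random tournament. The converse part uses the Sauer–Shelah lemma, a logarithmic Sobolev inequality and the minimax theorem. Our results replace the polynomial upper bound of Kahn, Kalai and Linial by a stretched exponential one, and they improve on majority voting by an exponential factor for every $\tau\in(0,1/2)$.

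**Index Terms.** Collective coin flipping, influence of coalitions, non-asymptotic bounds, phase transition, random coding.

## I. Introduction

Ben-Or and Linial [1] introduced collective coin flipping as a model of generating a common random bit when some participants cheat. Each of $n$ players announces a bit, and a Boolean function $f$ of the announcements is the outcome. Honest players announce independent fair bits. A coalition waits for these bits and then chooses its own. The central question is how much control a coalition of a given size must have.

The theorem of Kahn, Kalai and Linial (KKL) [2] implies that, for a balanced $f$ and a prescribed outcome, some coalition of $\tau n$ players obtains that outcome except with probability $n^{-c(\tau)}$. Chor conjectured in 1989 that this failure probability can be made exponentially small (see [4], [5]). Bourgain, Kahn and Kalai [4], [5] disproved the conjecture. For each $\tau<1/2$, they found a balanced function for which every such coalition fails to obtain the outcome $1$ with probability at least $n^{-C(\tau)}$.

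Those functions give no protection as coin-flipping protocols, because $O(\log n)$ players can obtain the outcome $0$ with certainty. A protocol has to keep both outcomes possible. What remains is the *coin-flipping form* of Chor's conjecture: for every $f$, can some coalition of $\tau n$ players obtain *at least one* of the two outcomes with exponentially small failure probability? We have not found this weaker form stated separately in print. In this paper we settle it for every $\tau$.

### A. Main Contributions

Let $\varepsilon^*(n,t)$ be the optimal success probability against $t$ cheaters (cf. (1)). Theorems 1 and 2 give non-asymptotic achievability and converse bounds on $\varepsilon^*(n,t)$. Theorem 3 gives the asymptotics for $t=\lfloor\tau n\rfloor$.

First, we determine $\lim -\frac1n\log\varepsilon^*$ exactly. The limit is zero for $\tau\le 1/3$ and positive for $1/3<\tau<1/2$. Thus the coin-flipping form of Chor's conjecture has a phase transition at one third of the players.

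Second, we show that the conjecture survives in a weaker form below the threshold. For every $\tau>0$, the success probability is at most $\exp(-n^{\Omega(\tau)})$. Hence the polynomial behavior found in [4], [5] cannot hold for both outcomes at once.

Third, for $\tau<1/3$ we construct balanced protocols with success probability $\exp(-O(\sqrt n))$, and $\exp(-n^{O(\tau)})$ when $\tau$ is small. We do not determine the exact power of $n$ in this range.

### B. Related Works

Most work on one-round protocols concerns sublinear coalitions and constant failure probability. Ajtai and Linial [3] constructed almost balanced functions that resist $\Omega(n/\log^2 n)$ players. Friedgut [6] conjectured that $o(n)$ players can obtain one of the two outcomes even when messages are long. Filmus *et al.* [7] treated arbitrarily biased bits. Chattopadhyay and Gurumukhani [8] recently proved the conjecture, and Friedgut [9] reduced the coalition size. With many rounds, a constant success probability is possible for every $\tau<1/2$ [10], [11]. For one round and fixed $\tau$, the best earlier bounds that we know are the polynomial upper bound from [2] and exponentially small lower bounds, such as that of majority voting.

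Several of our ingredients are classical. Random committees go back to Bracha [12]. Random tournaments in which every small set is dominated are due to Erdős [13]. Forcing an outcome resembles coding against localized errors [14], where the encoder knows which positions may be corrupted and signals on a lightly corrupted block. Our second construction is a variant of the one in [3], and its analysis follows the random-clause arguments of [5].

The converse uses, as a tool, a boosting statement for monotone families (Proposition 1). It is in the spirit of the Friedgut–Bourgain theorems [17] and the isoperimetric conjectures of Kahn and Kalai [18]. Its proof passes to a well-behaved component of a measure, an idea used by Austin [19]. It also draws on Gross's link between logarithmic Sobolev inequalities and hypercontractivity [20], and on Marton's sequential coupling [21].

## II. Problem Formulation

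### Notation

We write $[n]=\{1,\ldots,n\}$ and identify a binary string with the set of its ones. The measure $\mu_p$ includes each element independently with probability $p$, and $\mu=\mu_{1/2}$. A family of sets is an *up-set* if it is closed under taking supersets. For a string $X$, the string $X_{-j}$ omits coordinate $j$. Logarithms are natural unless a base is shown. We write $h$ for binary entropy, $D(\cdot\|\cdot)$ for relative entropy, and $d(\cdot\|\cdot)$ for its binary version. For $\rho\ge0$,
$$\mathrm{Ent}_\nu(\rho)=\mathbb E_\nu[\rho\log\rho]-\mathbb E_\nu[\rho]\log\mathbb E_\nu[\rho].$$

### A. Protocols and Coalitions

A protocol is a function $f:2^{[n]}\to\{0,1\}$. It is *balanced* if $\mu(f=1)=1/2$.

**Definition 1.** Given a coalition $S\subseteq[n]$, an honest input $X\subseteq[n]\setminus S$ *forces* the outcome $b$ if $f(X\cup W)=b$ for every $W\subseteq S$. Let $\pi_b(f,S)$ be the probability that a uniform $X\subseteq[n]\setminus S$ forces $b$.

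Thus $\pi_b(f,S)$ is the probability that $S$ fails when it plays optimally for the outcome $1-b$. It does not increase when $S$ grows. In the notation of [5], $\pi_0=1-J_S^+$ and $\pi_1=1-J_S^-$.

### B. Definition of the Fundamental Limit

**Definition 2.** The success probability of $f$ against $t$ cheaters, and its optimal value, are
$$\varepsilon(f,t):=\min_{|S|\le t}\ \min_{b\in\{0,1\}}\pi_b(f,S),\qquad \varepsilon^*(n,t):=\max_f\varepsilon(f,t).\tag{1}$$

If $2t\ge n$, then $\varepsilon^*(n,t)=0$. Indeed, take two coalitions that cover $[n]$. An input forcing $0$ against the first and an input forcing $1$ against the second would have a common completion. We therefore assume $2t<n$.

Our converse bounds hold for all protocols and our constructions are balanced. Every result below is thus unchanged if (1) is restricted to balanced $f$.

## III. Main Results and Discussions

### A. Preliminary Definitions

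Let $B(m,r)$ be the probability that $m$ fair bits contain at most $r$ ones. For $\tau\in(0,1/2)$, define
$$E(\tau):=\begin{cases}0,&\tau\le 1/3,\\[2pt] (1-\tau)\Big(\log2-h\big(\tfrac{1-2\tau}{1-\tau}\big)\Big),&\tau>1/3,\end{cases}\qquad\quad \gamma(\tau):=\log_2\frac{1+\tau}{1-\tau}.$$

### B. Non-Asymptotic Bounds

**Theorem 1.** *Let $2t<n$ and $\delta>0$. Put $L=\lceil\sqrt n\rceil$ and $k=\lceil 3L/\delta^2\rceil$. There is a balanced protocol $f$ with*
$$\varepsilon(f,t)\ \ge\ 4^{-k}\,B(n-t,\ n-2t-6\delta n-k).\tag{2}$$

The proof is in Section IV. The protocol has many committees of $k$ players, each labelled with an outcome. A committee is active when its fraction of ones exceeds a threshold. Conflicts between active committees are resolved by a fixed tournament.

The binomial term in (2) is the probability that the honest input has so few ones that the coalition can activate only a short list of committees. The factor $4^{-k}$ pays for activating one more committee, which has the desired label and beats the whole list.

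**Theorem 2.** *(a) If $2t<n$, then*
$$\varepsilon^*(n,t)\le B(n-t,\ n-2t-1).\tag{3}$$
*(b) For every $\tau\in(0,1/2)$ there is $C_\tau>0$ such that, for all $n$,*
$$\varepsilon^*(n,\lfloor\tau n\rfloor)\le\exp\big(2-C_\tau\, n^{\tau/5121}\big).\tag{4}$$

The proof is in Section V. The bound (3) matches the binomial term in (2). It tends to one when $\tau<1/3$, and (4) covers that range. We have not optimized the constant $5121$.

### C. Asymptotic Characterization and Further Discussions

**Theorem 3.** *Fix $\tau\in(0,1/2)$ and let $\Lambda_n:=-\log\varepsilon^*(n,\lfloor\tau n\rfloor)$. Then $\Lambda_n/n\to E(\tau)$. More precisely, the following hold with constants depending on $\tau$.*

*(a) If $1/3\le\tau<1/2$, then*
$$nE(\tau)-O(1)\le\Lambda_n\le nE(\tau)+O(n^{5/6}).$$

*(b) If $0<\tau<1/3$, then*
$$\Omega\big(n^{\tau/5121}\big)\le\Lambda_n\le O\big(\min\{\sqrt n,\ n^{\gamma(\tau)}\log n\}\big).$$

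The proof is in Section VI. We make three remarks.

First, $E(\tau)>0$ exactly when $\tau>1/3$. The coin-flipping form of Chor's conjecture is therefore true for $\tau>1/3$ and false for $\tau\le1/3$.

Second, the threshold has a simple meaning. The honest members of a typical committee can guarantee a fraction $1-\tau$ of ones. If they toss fair coins instead, the coalition can raise the fraction only to about $\tau+(1-\tau)/2$. The first number exceeds the second exactly when $\tau<1/3$. By (3), no other way of signalling has a better threshold.

Third, $\gamma(\tau)=O(\tau)$. For small fixed $\tau$ and large $n$, part (b) gives $\Lambda_n=n^{\Theta(\tau)}$, with absolute constants in the exponent.

### D. Comparison with Majority Voting

Majority voting has exponent $(1-\tau)\big(\log2-h(\frac{1-2\tau}{2(1-\tau)})\big)$. This exceeds $E(\tau)$ for every $\tau\in(0,1/2)$.

| $\tau$ | $0.25$ | $1/3$ | $0.40$ | $0.45$ |
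|---|---|---|---|---|
| Majority voting | $0.042$ | $0.087$ | $0.146$ | $0.214$ |
| Optimal exponent $E(\tau)$ | $0$ | $0$ | $0.034$ | $0.120$ |

## IV. Proof of the Non-Asymptotic Achievability Bound (Theorem 1)

### A. Preliminaries

Let $\alpha=t/n$ and $r=n-2t-6\delta n-k$. We may assume $r\ge0$, since otherwise (2) is trivial. Then
$$\delta\le\tfrac16,\qquad \delta^2n\ge\delta^2k\ge3L,\qquad 1-\alpha-2\delta\ge\tfrac12+\delta.\tag{5}$$
Put $N=7nL2^L$. Since $n\le L^2$, we have $2N\le14L^32^L\le e^{3.4L}$.

### B. Random Committees

Draw $2N$ committees independently, each a list of $k$ independent uniform elements of $[n]$. Label $N$ of them $0$ and the others $1$. For $Y\subseteq[n]$, let $a_v(Y)$ be the fraction of the entries of committee $v$ that lie in $Y$. Call $v$ *active* on $Y$ if
$$a_v(Y)>1-\alpha-\delta.$$

With positive probability, the committees have both of the following properties.

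- **(P1)** For every $Y$, fewer than $L$ committees satisfy $a_v(Y)\ge|Y|/n+\delta$.
- **(P2)** At most half of all sets $Y$ have an active committee.

To see this, fix $Y$ and $v$. By Hoeffding's inequality, $a_v(Y)\ge|Y|/n+\delta$ has probability at most $e^{-2\delta^2k}\le e^{-6L}$. Hence (P1) fails with probability at most
$$2^n(2N)^Le^{-6L^2}\le e^{-1.9L^2}<0.15.$$
If $|Y|\le(\frac12+\delta)n$, then (5) shows that an active committee satisfies $a_v(Y)>|Y|/n+\delta$. The expected fraction of sets with an active committee is therefore at most
$$e^{-2\delta^2n}+2Ne^{-6L}\le e^{-6}+e^{-2.6}<0.08.$$
By Markov's inequality, (P2) fails with probability less than $0.16$. Fix committees that satisfy both properties.

### C. Description of the Protocol

Take a tournament on the committees, to be chosen below. If some committee is active on $Y$ and beats every other committee active on $Y$, let $f(Y)$ be its label. There is at most one such committee. By (P2), this rule defines $f$ on at most half of all sets. Define $f$ on the remaining sets so that it is balanced.

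### D. Choice of the Tournament

Fix an outcome $b$, a coalition $S$ of size $t$, and a set $X\subseteq[n]\setminus S$ with $|X|\le r$. For a committee $v$, form $X_v$ by adding to $X$ all entries of $v$ that lie outside $S$.

Call $v$ *eligible* if it has label $b$ and $a_v(S)<\alpha+\delta$. By (P1), at least $N-L$ committees are eligible. An eligible $v$ satisfies
$$a_v(X_v)=1-a_v(S)>1-\alpha-\delta,$$
so it is active on $X_v\cup W$ for every $W\subseteq S$.

Let $\mathcal L_v$ be the set of committees other than $v$ that are active on $X_v\cup S$. Since
$$|X_v\cup S|\le r+k+t\le(1-\alpha-2\delta)n,$$
property (P1) gives $|\mathcal L_v|<L$. Activity is monotone in $Y$, so every committee other than $v$ that is active on some $X_v\cup W$ lies in $\mathcal L_v$. It follows that
$$v\text{ is eligible and beats all of }\mathcal L_v\quad\Longrightarrow\quad X_v\text{ forces }b.\tag{6}$$

Join two eligible committees $u,v$ if $u\in\mathcal L_v$ or $v\in\mathcal L_u$. This graph has average degree at most $2L$. By Turán's theorem, it has an independent set $\mathcal I$ with
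$$|\mathcal I|\ge\frac{N-L}{2L+1}\ge2n2^L.$$

Now orient all pairs of committees independently and uniformly. For $v\in\mathcal I$, the events that $v$ beats all of $\mathcal L_v$ involve disjoint sets of pairs. Each has probability at least $2^{-L}$. The probability that none occurs is thus at most $e^{-2n}$.

There are at most $2\cdot3^n<e^{2n}$ triples $(b,S,X)$. Hence one tournament provides, for every triple, a committee $v$ that satisfies the hypothesis of (6). Fix this tournament.

### E. Final Steps

Fix $b$ and $S$. Map each $X$ with $|X|\le r$ to a set $X_v$ that forces $b$. The set $X$ can be recovered from $X_v$, from $v$, and from the restriction of $X$ to the entries of $v$. Each image therefore has at most $N2^k$ preimages. By (5), $k\ge108L$, so $N2^k\le4^k$. Hence $\pi_b(f,S)\ge4^{-k}B(n-t,r)$. ∎

## V. Proof of the Non-Asymptotic Converse Bounds (Theorem 2)

### A. The Binomial Bound

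We use the Sauer–Shelah lemma [15], [16]: if $\mathcal X\subseteq\{0,1\}^m$ has more than $\sum_{i<r}\binom mi$ elements, then on some set of $r$ coordinates its elements realize all $2^r$ patterns.

Suppose $\varepsilon(f,t)>B(n-t,n-2t-1)$, and take any $S$ of size $t$. The inputs that force $0$ against $S$ realize all patterns on some $R\subseteq[n]\setminus S$ with $|R|=n-2t$.

The set $S'=[n]\setminus(S\cup R)$ has size $t$, so some $X'\subseteq S\cup R$ forces $1$ against $S'$. Choose $X\subseteq S'\cup R$ that forces $0$ against $S$ and agrees with $X'$ on $R$. Then $X\cup X'$ completes both inputs, which is a contradiction. This proves (3).

### B. A Component with a Logarithmic Sobolev Inequality

In this subsection and the next two, fix $\delta\in(0,1/32]$ and put $p_0=\frac12-4\delta$. For a probability measure $\nu$ on $2^{[n]}$ and $X\sim\nu$, write
$$q_j^\nu:=\nu(j\in X\mid X_{-j}).$$

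**Lemma 1.** *Let $\mathcal A$ be an up-set with $\mu_{p_0}(\mathcal A)\ge e^{-c}$. There are $p\in[p_0,p_0+\delta]$ and a probability measure $\nu$ supported on $\mathcal A$ such that*
$$\sum_j\mathbb E_\nu(q_j^\nu-p)^2\le c/\delta,\tag{7}$$
*and such that every $g:2^{[n]}\to[0,\infty)$ satisfies*
$$\mathrm{Ent}_\nu(g^2)\le20\,\mathbb E_\nu\sum_{j\notin X}\big(g(X\cup\{j\})-g(X)\big)^2.\tag{8}$$

*Proof.* By the mean value theorem, some $p\in[p_0,p_0+\delta]$ satisfies $\frac{d}{dp}\log\mu_p(\mathcal A)\le c/\delta$. Let $J(\nu)$ denote the left side of (7).

For $\nu_0=\mu_p(\cdot\mid\mathcal A)$, the value $q_j^{\nu_0}$ is $1$ when $j$ is pivotal for $\mathcal A$ and is $p$ otherwise. Russo's formula [22] states that $\frac{d}{dp}\mu_p(\mathcal A)=\sum_j\mu_p(j\text{ is pivotal})$. Hence
$$J(\nu_0)=p(1-p)^2\,\frac{d}{dp}\log\mu_p(\mathcal A)\le\frac{c}{2\delta}.$$

For any $\nu$, the chain rule, convexity and $p\in[3/8,1/2]$ give
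$$D(\nu\|\mu_p)\le\sum_j\mathbb E_\nu\, d(q_j^\nu\|p)\le\frac{J(\nu)}{p(1-p)}\le5J(\nu).$$
Choose $\nu$ to minimize the continuous function
$$\Xi(\nu):=10J(\nu)-D(\nu\|\mu_p)$$
over all probability measures supported on $\mathcal A$. Then $5J(\nu)\le\Xi(\nu)\le\Xi(\nu_0)\le10J(\nu_0)$, which proves (7).

For (8), we may normalize $\rho=g^2$ so that $\mathbb E_\nu\rho=1$. For small $\eta>0$, write $\nu=w_1\nu_1+w_2\nu_2$, where
$$w_1=\eta,\qquad w_2=1-\eta,\qquad\nu_1=\rho\nu,\qquad\nu_2=\frac{1-\eta\rho}{1-\eta}\,\nu.$$
The usual decompositions of relative entropy and of mean squared error give
$$\sum_iw_iD(\nu_i\|\mu_p)-D(\nu\|\mu_p)=\sum_iw_iD(\nu_i\|\nu)\ge\eta\,\mathrm{Ent}_\nu(\rho),$$
$$\sum_iw_iJ(\nu_i)-J(\nu)=\sum_iw_i\sum_j\mathbb E_{\nu_i}(q_j^{\nu_i}-q_j^\nu)^2.$$
The term $i=2$ in the last line is $O(\eta^2)$. By minimality, $\Xi(\nu)\le\sum_iw_i\Xi(\nu_i)$. Dividing by $\eta$ and letting $\eta\to0$, we obtain
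$$\mathrm{Ent}_\nu(\rho)\le10\sum_j\mathbb E_{\nu_1}(q_j^{\nu_1}-q_j^\nu)^2.\tag{9}$$

Fix $j$ and $X_{-j}$, and write $q=q_j^\nu$. Let $\rho_0$ and $\rho_1$ be the values of $\rho$ without and with $j$, and put $\bar\rho=(1-q)\rho_0+q\rho_1$. Then $\bar\rho$ is the density of $X_{-j}$ under $\nu_1$ relative to $\nu$, and $\bar\rho\ge q(1-q)(\rho_0+\rho_1)$. When $\bar\rho>0$,
$$\bar\rho\,(q_j^{\nu_1}-q)^2=\frac{q^2(1-q)^2(\rho_1-\rho_0)^2}{\bar\rho}\le q(1-q)\frac{(\rho_1-\rho_0)^2}{\rho_0+\rho_1}\le2(1-q)\big(\sqrt{\rho_1}-\sqrt{\rho_0}\big)^2.$$
Averaging under $\nu$ and substituting in (9) proves (8). ∎

### C. Rare Events under One-Sided Noise

Put
$$\kappa=\frac{\delta}{320},\qquad s=\Big\lceil\log_2\frac2\delta\Big\rceil,\qquad K=\frac2\delta\Big(\frac4\delta\Big)^{s}.$$

**Lemma 2.** *Suppose that $\nu$ satisfies (8). Let $X\sim\nu$ and $R\sim\mu_\delta$ be independent, and let $Z=X\cup R$. If the families $\mathcal E,\mathcal F$ satisfy $\Pr\{X\in\mathcal E,\,Z\in\mathcal F\}\ge\delta\Pr\{Z\in\mathcal F\}$, then*
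$$\Pr\{Z\in\mathcal F\}\le\big(K\nu(\mathcal E)\big)^{1+\kappa}.$$

*Proof.* Let $\rho(x)=\Pr\{x\cup R\in\mathcal F\}$ and $\theta=\mathbb E_\nu\rho=\Pr\{Z\in\mathcal F\}$. The cases $\theta=0$ and $\theta=1$ are immediate, so assume $0<\theta<1$.

For all $x$ and $j$, we have $\rho(x\cup\{j\})\le\rho(x)/\delta$. If $\rho(x)>0$, put $r_j=\Pr\{j\in R\mid x\cup R\in\mathcal F\}$, so that $\rho(x\cup\{j\})=\rho(x)r_j/\delta$. The conditional law of $R$ has relative entropy $\log(1/\rho(x))$ from the product measure $\mu_\delta$. Thus
$$\log\frac1{\rho(x)}\ge\sum_jd(r_j\|\delta)\ge\sum_j\big(\sqrt{r_j}-\sqrt\delta\big)^2,$$
and consequently
$$\sum_j\Big(\sqrt{\rho(x\cup\{j\})}-\sqrt{\rho(x)}\Big)^2\le\frac{\rho(x)}{\delta}\log\frac1{\rho(x)}.\tag{10}$$

Let $M(a)=\mathbb E_\nu[\rho\,\mathbf 1\{\rho>a\}]$. For $a\ge\theta^\kappa$, apply (8) to
$$g=\big(\sqrt\rho-\sqrt{a/\delta}\big)_+.$$
If $\rho(x)\le a$, then $g$ vanishes at $x$ and at every $x\cup\{j\}$. Also, $g$ is a $1$-Lipschitz function of $\sqrt\rho$. By (10), the right side of (8) is at most $20(\kappa/\delta)\log(1/\theta)M(a)$.

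For the left side, Markov's inequality gives $\nu(g>0)\le\theta/a\le\theta^{1/2}$. Moreover, $g^2\ge\rho/4$ wherever $\rho>4a/\delta$. By Jensen's inequality,
$$\mathrm{Ent}_\nu(g^2)\ge\mathbb E_\nu[g^2]\log\frac1{\nu(g>0)}\ge\frac18M(4a/\delta)\log\frac1\theta.$$
Comparing the two sides gives $M(4a/\delta)\le M(a)/2$. This also holds, trivially, when $\nu(g>0)=0$.

Iterate $s$ times from $a=\theta^\kappa$. With $a_*=(4/\delta)^s\theta^\kappa$, we get $M(a_*)\le\delta\theta/2$. Therefore
$$\delta\theta\le\mathbb E_\nu[\mathbf 1_{\mathcal E}\,\rho]\le a_*\nu(\mathcal E)+\delta\theta/2,$$
that is, $\theta^{1-\kappa}\le K\nu(\mathcal E)$. Since $\theta\le\theta^{(1-\kappa)(1+\kappa)}$, the lemma follows. ∎

### D. Boosting an Up-Set

**Proposition 1.** *There is a constant $C(\delta)$ with the following property. If $c\ge1$ and $\mathcal A$ is an up-set with $\mu_{p_0}(\mathcal A)\ge e^{-c}$, then some $T\subseteq[n]$ satisfies*
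$$|T|\le C(\delta)\,c^{1+320/\delta}\qquad\text{and}\qquad\Pr_{Y\sim\mu}\{Y\cup T\in\mathcal A\}\ge0.9.$$

*Proof.* Take $p$ and $\nu$ from Lemma 1, and let $Z=X\cup R$ as in Lemma 2. Then $Z\in\mathcal A$ with probability one. Define the events
$$\mathcal E_j=\{q_j^\nu>p+\delta\},\qquad\mathcal F_j=\big\{\Pr\{\mathcal E_j\mid Z_{-j}\}>\delta\big\}.$$
By (7), $\sum_j\nu(\mathcal E_j)\le V:=c/\delta^3$. By Lemma 2, $\Pr\{\mathcal F_j\}\le(K\nu(\mathcal E_j))^{1+\kappa}$. Outside $\mathcal F_j$,
$$\Pr\{j\in Z\mid Z_{-j}\}\le\delta+\mathbb E[q_j^\nu\mid Z_{-j}]\le p+3\delta\le\tfrac12.\tag{11}$$

We couple $Z$ with $Y\sim\mu$ through independent uniform variables $U_1,\ldots,U_n$ on $[0,1]$. Put $j$ in $Y$ if $U_j\le1/2$. Put $j$ in $Z$ if $U_j\le z_j$, where $z_j$ is the conditional probability that $j\in Z$ given the earlier coordinates of $Z$. Jensen's inequality and (11) give
$$\Pr\{j\in Z\setminus Y\}=\mathbb E\big(z_j-\tfrac12\big)_+\le\mathbb E\big(\Pr\{j\in Z\mid Z_{-j}\}-\tfrac12\big)_+\le\Pr\{\mathcal F_j\}.$$

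Let $\beta=(10K^{1+\kappa}V)^{-1/\kappa}$ and $T=\{j:\nu(\mathcal E_j)>\beta\}$. Then
$$\Pr\{Z\not\subseteq Y\cup T\}\le\sum_{j\notin T}\big(K\nu(\mathcal E_j)\big)^{1+\kappa}\le K^{1+\kappa}\beta^\kappa V=0.1.$$
Since $\mathcal A$ is an up-set, $Y\cup T\in\mathcal A$ with probability at least $0.9$. Finally, $|T|\le V/\beta=C(\delta)c^{1+1/\kappa}$. ∎

### E. Reduction to Two Robust Up-Sets

Let $t=\lfloor\tau n\rfloor$, and suppose $\varepsilon(f,t)=e^{-\Lambda}>0$.

As in [1], we may assume that $f$ is increasing. Indeed, fix a coordinate and sort the two values of $f$ along every edge in that direction. If the coordinate belongs to $S$, every forcing input remains forcing. If it does not, pair the honest inputs that differ in that coordinate; the number of inputs in a pair that force $b$ does not decrease. Repeated sorting ends at an increasing function, and no $\pi_b(f,S)$ has decreased.

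For $S\subseteq[n]$, define the up-sets
$$\mathcal A_S=\{X:f(X\setminus S)=1\},\qquad\mathcal B_S=\big\{X:f\big([n]\setminus(X\setminus S)\big)=0\big\}.$$
Then $\mu(\mathcal A_S)=\pi_1(f,S)$ and $\mu(\mathcal B_S)=\pi_0(f,S)$. Since $f$ is increasing, every member of $\mathcal A_S$ intersects every member of $\mathcal B_S$.

Set $\delta=\tau/16$, so that $p_0=\frac12(1-\frac\tau2)$. If $X\sim\mu$ and $S_0\sim\mu_{\tau/2}$ are independent, then $X\setminus S_0\sim\mu_{p_0}$. By Markov's inequality, $|S_0|\le3\tau n/4$ with probability at least $1/3$. Applying the definition of $\Lambda$ to the coalition $S\cup S_0$ gives
$$\mu_{p_0}(\mathcal A_S),\ \mu_{p_0}(\mathcal B_S)\ \ge\ \tfrac13e^{-\Lambda}\qquad\text{whenever }|S|\le\tau n/4.\tag{12}$$

Put $c=\Lambda+2$ and $m=C(\delta)c^{1+320/\delta}$. Call a set *small* if it has at most $m$ elements. Suppose, for a contradiction, that
$$(200c+1)\,m\le\tau n/4.\tag{13}$$

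Consider the potential
$$\varphi(S)=-\log\mu_{p_0}(\mathcal A_S)-\log\mu_{p_0}(\mathcal B_S).$$
Both terms are nonnegative and nondecreasing in $S$. By (12), $\varphi(S)\le2c$ when $|S|\le\tau n/4$.

Start from $S=\emptyset$, and add a small set to $S$ whenever this raises $\varphi$ by more than $0.01$. By (13), the process stops after at most $200c$ steps. The final set $S$ satisfies (12). Writing $\mathcal A=\mathcal A_S$ and $\mathcal B=\mathcal B_S$, we have for every small $T$
$$\mu_{p_0}\{X:X\setminus T\in\mathcal A\}\ge0.99\,\mu_{p_0}(\mathcal A),\qquad\mu_{p_0}\{X:X\setminus T\in\mathcal B\}\ge0.99\,\mu_{p_0}(\mathcal B).\tag{14}$$

### F. Final Steps

Let $\sigma$ be any distribution on small sets, and define the up-set
$$\mathcal A^\sigma=\Big\{X:\Pr_{T'\sim\sigma}\{X\setminus T'\in\mathcal A\}\ge0.9\Big\}.$$
By (14) and Markov's inequality, $\mu_{p_0}(\mathcal A^\sigma)\ge0.9\,\mu_{p_0}(\mathcal A)\ge e^{-c}$. Proposition 1 gives a small $T$ with
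$$\Pr_{Y\sim\mu,\ T'\sim\sigma}\big\{(Y\cup T)\setminus T'\in\mathcal A\big\}\ge0.81.$$
This holds for every $\sigma$. By the minimax theorem, there is a distribution $\sigma^*$ on small sets such that
$$\Pr_{Y\sim\mu,\ T\sim\sigma^*}\big\{(Y\cup T)\setminus T'\in\mathcal A\big\}\ge0.81\qquad\text{for every small }T'.\tag{15}$$

Now apply the first step to $\mathcal B$ and $\sigma^*$. The complement $Y^{\mathrm c}$ also has law $\mu$, so some small $T'$ satisfies
$$\Pr_{Y\sim\mu,\ T\sim\sigma^*}\big\{(Y^{\mathrm c}\cup T')\setminus T\in\mathcal B\big\}\ge0.81.\tag{16}$$

The events in (15) and (16) must occur together for some $Y$ and $T$. However, $(Y\cup T)\setminus T'$ and $(Y^{\mathrm c}\cup T')\setminus T$ are disjoint, whereas members of $\mathcal A$ and $\mathcal B$ intersect. Hence (13) is false, and
$$\tau n/4<201\,C(\delta)\,c^{\,2+5120/\tau}.$$
Since $c\ge1$ and $2+5120/\tau\le5121/\tau$, we get $\Lambda+2=c\ge C_\tau n^{\tau/5121}$. This proves (4). ∎

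## VI. Proof of the Asymptotic Characterization (Theorem 3)

Throughout this section, $t=\lfloor\tau n\rfloor$, $\alpha=t/n$, and $n$ is large. We use the standard estimate
$$\frac{1}{m+1}\,e^{-m(\log2-h(r/m))}\le B(m,r)\le e^{-m(\log2-h(r/m))}\qquad\text{for integers }0\le r\le m/2.\tag{17}$$

### A. Achievability Proof

Suppose $\tau\ge1/3$. Apply Theorem 1 with $\delta=n^{-1/6}$, so that $k=O(n^{5/6})$. The ratio of the second argument of $B$ in (2) to the first is $\frac{1-2\tau}{1-\tau}-\Theta(n^{-1/6})$. The function $h$ is Lipschitz near $\frac{1-2\tau}{1-\tau}$, so (17) gives $\Lambda_n\le nE(\tau)+O(n^{5/6})$.

Suppose $\tau<1/3$. Apply Theorem 1 with $\delta=(1-3\tau)/24$, so that $k=O(\sqrt n)$. The second argument of $B$ exceeds $(n-t)/2$, so the binomial term is at least $1/2$. Hence $\Lambda_n=O(\sqrt n)$.

It remains to prove $\Lambda_n=O(n^{\gamma(\tau)}\log n)$. Since $\gamma(1/5)>1/2$, we may assume $\tau<1/5$.

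*1) The protocol.* Put
$$k=\lceil\log_2n\rceil,\qquad N=20n,\qquad\lambda=128\log(2N),\qquad m=\Big\lceil\lambda\Big(\frac2{1-\alpha}\Big)^k\Big\rceil.$$
A *term* is a conjunction of $k$ independent uniform literals. A *candidate* is a list of $m$ independent terms. Draw $N$ candidates with each label, all independently. A candidate is *silent* on $Y$ if $Y$ satisfies none of its terms.

Let $f(Y)=b$ if some candidate with label $b$ is silent and no candidate with label $1-b$ is silent. The other values of $f$ are chosen at the end.

Fix $S$ with $|S|=t$. An honest input *confirms* a term if all its literals lie outside $S$ and are true. It *refutes* the term if some literal outside $S$ is false. Below, $\mu$ is the uniform measure on honest inputs, and $a(x,x')$ is the fraction of honest coordinates on which $x$ and $x'$ agree.

*2) Most inputs confirm a term of every candidate with a given label.* Expose the terms of one candidate in turn. Let $\mathcal X$ be the set of inputs that have confirmed none so far, and suppose $\mu(\mathcal X)>1/(2N)$.

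The next term lies outside $S$ with probability $(1-\alpha)^k$. Given this, the fraction $\xi$ of $\mathcal X$ that confirms it has mean $2^{-k}$. Splitting at $a=\frac12+\frac1k$ and using Hoeffding's inequality, we get
$$\mathbb E\xi^2=\mathbb E_{x,x'\in\mathcal X}\Big(\frac{a(x,x')}2\Big)^k\le4^{-k}\Big(1+\frac2k\Big)^k+4N^2e^{-2(n-t)/k^2}\le8\cdot4^{-k}.$$
By the Paley–Zygmund inequality, $\xi\ge2^{-k-1}$ with conditional probability at least $1/32$.

Call a step successful if it removes at least a fraction $2^{-k-1}$ of $\mathcal X$, or if already $\mu(\mathcal X)\le1/(2N)$. The number of successful steps stochastically dominates a binomial variable with mean
$$m(1-\alpha)^k/32\ge2^{k+2}\log(2N).$$
After $2^{k+1}\log(2N)$ successes, $\mu(\mathcal X)\le1/(2N)$. By the Chernoff bound, the final $\mathcal X$ is larger than this with probability at most $\exp(-2^{k-1}\log(2N))\le(2N)^{-n/2}$.

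Let $\mathcal G_b(S)$ be the set of inputs that confirm a term of every candidate with label $b$. A union bound over coalitions and candidates shows that, with probability $1-o(1)$,
$$\mu(\mathcal G_b(S))\ge\tfrac12\qquad\text{for all }b\text{ and all }S\text{ of size }t.\tag{18}$$

*3) Enough inputs refute all terms of some candidate.* Fix $S$ and $b$. Condition on the candidates with label $1-b$, and suppose $\mu(\mathcal G_{1-b}(S))\ge1/2$. For a candidate with label $b$, let $Q$ be the measure of the inputs in $\mathcal G_{1-b}(S)$ that refute all its terms.

A fixed input fails to refute a random term with probability $\zeta=(\frac{1+\alpha}2)^k$. Thus
$$\mathbb EQ\ge\tfrac12(1-\zeta)^m,\qquad m\zeta=O\big(n^{\gamma(\tau)}\log n\big)=o(n).$$
Two inputs with agreement $a$ both fail to refute a term with probability $\zeta_a=(\alpha+(1-\alpha)a/2)^k\le\zeta$. They both refute all $m$ terms with probability
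$$(1-2\zeta+\zeta_a)^m\le(1-\zeta)^{2m}e^{2m\zeta_a}.$$

Since $\tau<1/5$, we can fix $\eta>0$ with $\omega:=\frac{2\tau}{1-\tau}+\frac12+\eta<1$. For $a\le\frac12+\eta$, we have $m\zeta_a\le2\lambda\omega^k=o(1)$. The remaining pairs of inputs have measure $e^{-\Omega(n)}$, and for them $e^{2m\zeta_a}\le e^{o(n)}$. Hence
$$\mathbb EQ^2\le(1+o(1))(1-\zeta)^{2m}.$$
By the Paley–Zygmund inequality, $Q\ge\frac14(1-\zeta)^m$ with probability at least $1/20$. All $N$ candidates with label $b$ miss this bound with probability at most $e^{-n}$.

*4) Conclusion of the construction.* There are at most $2^{n+1}$ pairs $(S,b)$. We can therefore fix the candidates so that (18) holds and, for every pair, some candidate with label $b$ has $Q\ge\frac14(1-\zeta)^m$.

Consider an input counted by this $Q$. On each of its completions, that candidate is silent and no candidate with label $1-b$ is silent. The input thus forces $b$, and
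$$\varepsilon(f,t)\ge\tfrac14(1-\zeta)^m=\exp\big(-O(n^{\gamma(\tau)}\log n)\big).$$
By (18), each value has been assigned to at most half of all sets $Y$. The remaining values can be chosen to make $f$ balanced.

### B. Converse Proof

For $\tau>1/3$, the bounds (3) and (17) give $\Lambda_n\ge nE(\tau)-O(1)$. For $\tau=1/3$, this inequality is trivial. The lower bound in part (b) is (4). Together with the achievability bounds, these show that $\Lambda_n/n\to E(\tau)$ for every $\tau\in(0,1/2)$. ∎

## VII. Conclusion

We determined the optimal exponent of the success probability of one-round collective coin flipping for every constant fraction of cheaters. The coin-flipping form of Chor's conjecture holds exactly when this fraction exceeds $1/3$. Below $1/3$, the optimal success probability lies between two stretched exponentials.

Several questions remain. Our bounds on the power of $n$ for $\tau<1/3$ differ by a constant factor, and we do not know whether $\min\{1/2,\gamma(\tau)\}$ is the true value. The second-order term above the threshold and the width of the critical window at $n/3$ are also unknown. Finally, both of our protocols are obtained by random choice, and explicit protocols with the same performance would be of interest.

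## References

[1] M. Ben-Or and N. Linial, "Collective coin flipping," in *Randomness and Computation*, S. Micali, Ed., 1989.

[2] J. Kahn, G. Kalai, and N. Linial, "The influence of variables on Boolean functions," in *Proc. IEEE FOCS*, 1988.

[3] M. Ajtai and N. Linial, "The influence of large coalitions," *Combinatorica*, vol. 13, 1993.

[4] J. Kahn and G. Kalai, "Functions without influential coalitions," arXiv:1308.2794, 2013.

[5] J. Bourgain, J. Kahn, and G. Kalai, "Influential coalitions for Boolean functions," arXiv:1409.3033, 2014.

[6] E. Friedgut, "Influences in product spaces: KKL and BKKKL revisited," *Combin. Probab. Comput.*, vol. 13, 2004.

[7] Y. Filmus, L. Hambardzumyan, H. Hatami, P. Hatami, and D. Zuckerman, "Biasing Boolean functions and collective coin-flipping protocols over arbitrary product distributions," arXiv:1902.07426, 2019.

[8] E. Chattopadhyay and M. Gurumukhani, "A resolution of Friedgut's conjecture on influential coalitions," arXiv:2609.16401, 2026.

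[9] E. Friedgut, "Small influential coalitions in $[0,1]^n$ via the junta theorem," arXiv:2610.03086, 2026.

[10] A. Russell and D. Zuckerman, "Perfect information leader election in $\log^*n+O(1)$ rounds," *J. Comput. Syst. Sci.*, vol. 63, 2001.

[11] U. Feige, "Noncryptographic selection protocols," in *Proc. IEEE FOCS*, 1999.

[12] G. Bracha, "An $O(\log n)$ expected rounds randomized Byzantine generals protocol," *J. ACM*, vol. 34, 1987.

[13] P. Erdős, "On a problem in graph theory," *Math. Gazette*, vol. 47, 1963.

[14] R. Ahlswede, L. A. Bassalygo, and M. S. Pinsker, "Nonbinary codes correcting localized errors," *IEEE Trans. Inf. Theory*, vol. 39, 1993.

[15] N. Sauer, "On the density of families of sets," *J. Combin. Theory Ser. A*, vol. 13, 1972.

[16] S. Shelah, "A combinatorial problem; stability and order for models and theories in infinitary languages," *Pacific J. Math.*, vol. 41, 1972.

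[17] E. Friedgut, "Sharp thresholds of graph properties, and the $k$-SAT problem," with an appendix by J. Bourgain, *J. Amer. Math. Soc.*, vol. 12, 1999.

[18] J. Kahn and G. Kalai, "Thresholds and expectation thresholds," *Combin. Probab. Comput.*, vol. 16, 2007.

[19] T. Austin, "Measure concentration and the weak Pinsker property," *Publ. Math. IHÉS*, vol. 128, 2018.

[20] L. Gross, "Logarithmic Sobolev inequalities," *Amer. J. Math.*, vol. 97, 1975.

[21] K. Marton, "A measure concentration inequality for contracting Markov chains," *Geom. Funct. Anal.*, vol. 6, 1996.

[22] L. Russo, "On the critical percolation probabilities," *Z. Wahrsch. Verw. Gebiete*, vol. 56, 1981.
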